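\documentclass[a4paper,11pt]{amsart}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amssymb,mathtools,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\He}{\mathbb H}
\newcommand{\W}{\mathbb W}
\newcommand{\Ex}{\mathbb E}
\newcommand{\Pb}{\mathbb P}
\newcommand{\eps}{\varepsilon}
\renewcommand{\phi}{\varphi}
\newcommand{\de}{\partial}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\step}[1]{\par\medskip\textit{#1}.}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\Cp}{Cap}

\begin{document}

\title[The singular set of $H$-perimeter minimizers]{The singular set of $H$-perimeter minimizing boundaries in high dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

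\begin{abstract}
We prove that the boundary of any $H$-perimeter minimizer in the Heisenberg group $\He^n$ is an $H$-regular hypersurface outside a closed set of codimension at least $7-\eps$ in the boundary, provided that $n\ge n_0(\eps)$. The Simons cone shows that $7$ cannot be increased. For large $n$ the singular set has topological dimension at most $2n-7$, and this bound is attained. The proof rests on a monotonicity formula for the heat kernel density, whose errors vanish on average as $n\to\infty$.
\end{abstract}

\maketitle

\section{Introduction}

Sets of finite horizontal perimeter in $\He^n$ have had a structure theory since~\cite{FSS}, but little is known about those that minimize the perimeter. In $\R^N$, by the work of De Giorgi, Simons~\cite{Sim} and Federer~\cite{Fed}, a minimizing boundary is smooth outside a set of dimension at most $N-8$, and this is optimal~\cite{BDG}; see~\cite{Mag}. The basic question is whether a comparable theorem holds in $\He^n$.

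The regularity theorems known to us start from a surface that already has some regularity or is a graph, see for instance~\cite{CCM,CHY,MVi,SV}. For general minimizers and $n\ge2$, the first steps of De Giorgi's program are available: the Lipschitz approximation of Monti~\cite{Mo14}, the height bound of Monti and Vittone~\cite{MV}, and the improved approximations of Monti and Stefani~\cite{MS}. The decay of the excess was left open in~\cite{Mo15,MS}.

A bound of Euclidean strength on the singular set meets further obstacles. No monotonicity formula is available~\cite{DGN}, so blow-ups are not known to be cones. Non-flat minimizing cones exist in every $\He^n$, and the Bernstein property fails for intrinsic graphs when $n\ge2$~\cite{GV}. An identity of Simons type has given curvature estimates only under structural assumptions~\cite{GPV}.

We prove two results, with no a priori assumption on the minimizer. A point of $\de E$ is \emph{regular} if, near it, $\de E$ is an $H$-regular hypersurface in the sense of~\cite{FSS}. The other points form the relatively closed set $\Sing E$. Metric notions refer to the Carnot--Carath\'eodory distance, so that $\He^n$ has dimension $Q=2n+2$ and $\de E$ has dimension $Q-1$. We write $z_1$ for the first horizontal coordinate.

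\begin{theorem}\label{th:flat}
Let $n\ge2$. There is $\delta_0(n)>0$ with the following property. Let $E$ be an $H$-perimeter minimizer in $B_1$ such that $\{z_1>\delta_0\}\subset E\subset\{z_1>-\delta_0\}$ in $B_1$. Then every $y\in\de E\cap B_{1/2}$ is regular. Moreover, there is a vertical half-space $H_y$ such that $(E\triangle H_y)\cap B_r(y)$ lies within distance $C(n)r^{3/2}$ of $\de H_y$ for all $r\le1/2$. In particular, the horizontal normal is $\frac12$-H\"older continuous.
\end{theorem}

This criterion prepares the ground for our main result.

\begin{theorem}\label{th:main}
For every $\eps>0$ there is $n_0(\eps)$ with the following property. If $n\ge n_0(\eps)$ and $E$ is an $H$-perimeter minimizer in an open subset of $\He^n$, then
\[
\dim_{\mathcal H}\Sing E\le Q-8+\eps .
\]
The same bound holds for the upper Minkowski dimension of compact subsets of $\Sing E$.
\end{theorem}

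By a theorem of Gromov~\cite{Gro}, see also~\cite[Section~3]{Pan}, a subset of $\He^n$ of topological dimension $k>n$ has Hausdorff dimension at least $k+1$. Taking $\eps=1/2$ gives the following.

\begin{corollary}\label{cor:top}
For all sufficiently large $n$, the singular set of an $H$-perimeter minimizer in $\He^n$ has topological dimension at most $2n-7$.
\end{corollary}

Neither $Q-8$ nor $2n-7$ can be lowered. Let $n\ge4$ and let $C\subset\R^8$ be one side of the Simons cone. Its calibration lifts to a horizontal one, so $C\times\R^{2n-8}\times\R$ is a minimizer, compare~\cite{BSV}. Its singular set is the subgroup $\{0\}\times\R^{2n-8}\times\R$, of Hausdorff dimension $Q-8$ and topological dimension $2n-7$. Thus the optimal codimension of $\Sing E$ in $\de E$ tends to $7$ as $n\to\infty$.

Some restriction on $n$ is necessary. The hyperbolic paraboloid of $\He^n$ bounds a minimizer, see~\cite{GV}, and it fails to be $H$-regular along its characteristic set. This set has dimension $n$, which exceeds $Q-8$ for $n\le5$. We do not reach the endpoint $\eps=0$, our $n_0(\eps)$ is not explicit, and we do not discuss higher regularity.

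The proof of Theorem~\ref{th:main} uses the density $\Theta(x,s)$ obtained by integrating the heat kernel against the perimeter measure. In $\R^N$ it is monotone in $s$ by Huisken's formula~\cite{Hui}. In $\He^n$ there are error terms, which we cannot control pointwise. We show that they are of order $n^{-1/2}$ on most of any set whose capacity is comparable to its volume. To produce such sets, we pass to an extremal level set in a weak type estimate, in the spirit of~\cite{CP}. Since the gain comes only from $n\to\infty$, the other estimates must be independent of the dimension.

Section~\ref{sec:flat} proves Theorem~\ref{th:flat}. Sections~\ref{sec:var} and~\ref{sec:mono} contain the first variation and the monotonicity formula. Section~\ref{sec:red} gives a dimension-free substitute for the dimension reduction of Federer and of Cheeger and Naber~\cite{CN}; Simons' theorem enters there, through a limit set in $\R^7$. Section~\ref{sec:beta} treats the almost flat regime. Section~\ref{sec:end} proves a quantitative estimate, Theorem~\ref{th:weak}, from which Theorem~\ref{th:main} follows.

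\section{Preliminaries}

We collect here the notation and the known facts that we use. Unless otherwise stated, $C$, $c$ and the constants implied by $\lesssim$ are \emph{independent of $n$} and of the minimizer. They may depend on parameters that have been fixed. Constants $C_n$ may also depend on $n$. Integrals with no measure indicated, and $|A|$, refer to Lebesgue measure. We always assume $n\ge2$.

\subsection{The Heisenberg group}

Let $J$ be the complex structure of $\R^{2n}$. We take $\He^n=\R^{2n}\times\R$ with the product $(z,t)(\bar z,\bar t)=(z+\bar z,t+\bar t+\ip{Jz}{\bar z})$, and we write $z(x)$ for the first component of a point $x$. For $v\in\R^{2n}$ let
\[
X_v=\de_v+\ip{Jz}{v}T,\qquad T=\de_t,\qquad [X_v,X_{\bar v}]=2\ip{Jv}{\bar v}T .
\]
This identifies horizontal vectors with elements of $\R^{2n}$. The symbols $\nabla$, $\dv$, $\Delta$ denote the horizontal operators, and $B_r(x)$ is the Carnot--Carath\'eodory ball. We freely use left translations, dilations and unitary rotations. A \emph{vertical half-space} is a set $H=\{\ell_H>0\}$, where $\ell_H=\ip{z}{e_H}-c$ and $|e_H|=1$.

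Given a unit vector $e$, we write $z=(z_1,z_2,z')$ in an orthonormal basis that starts with $e,Je$. The subgroup $\W=\{z_1=0\}=\R\times\He^{n-1}$ is a Carnot group of homogeneous dimension $2n+1$. Each point is a product $(\xi e,0)w$ with $\xi=z_1$ and $w\in\W$. In the coordinates $(\xi,w)$ we have $X_1=\de_\xi-2z_2T$, while $X_2,\dots,X_{2n}$ act on $w$ as the horizontal fields of $\W$. We set $\Delta'=\Delta-X_1^2$.

\subsection{Perimeter minimizers}

If $E$ has locally finite $H$-perimeter, we write $\nabla\chi_E=\nu\sigma$, where $\sigma$ is the perimeter measure and $\nu$ the inner unit normal. Given $e$, let $\nu=\nu_1e+\nu'$ with $\nu'\perp e$. Then $|\nu'|\sigma$ is the integral over $\xi$ of the perimeter measures in $\W$ of the slices of $E$.

The set $E$ is a \emph{minimizer} in an open set if no compactly supported modification lowers its perimeter. It is \emph{entire} if the open set is $\He^n$. We take $\de E=\operatorname{spt}\sigma$. Minimizers satisfy two-sided density estimates for volume and perimeter. They are compact in $L^1_{\rm loc}$, with local Hausdorff convergence of the boundaries. By the height bound, if $0\in\de E$ and $\int_{B_1}|\nu-e|^2d\sigma$ is small, then in a smaller ball $E$ agrees with $\{z_1>0\}$ outside a thin slab. For these facts, whose constants depend on $n$, see~\cite{MV}. At $\sigma$-a.e.\ point $y$, the blow-ups of $E$ converge to the vertical half-space $H_y$ through $y$ with normal $\nu(y)$~\cite{FSS}.

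\begin{lemma}[Calibration]\label{lem:cal}
Let $E$ be a minimizer in a neighborhood of the closure of a ball $B$, or let $E$ be entire and $B=\He^n$. There is a measurable horizontal field $\Xi$ with $|\Xi|\le1$ and $\dv\Xi=0$ in $B$ such that, for Lipschitz $\phi$ with compact support in $B$,
\begin{equation}\label{eq:cal}
\int\phi\,d\sigma=-\int_E\ip{\Xi}{\nabla\phi}\le\int|\ip{\Xi}{\nabla\phi}| .
\end{equation}
\end{lemma}

\begin{proof}
Let $B$ be a ball and let $F$ be the intersection of $E$ with a slightly larger smooth domain. Let $v_j$ minimize $\int|\nabla v|+\frac12\int m_j(v-\chi_F)^2$, where $m_j=1$ in $B$ and $m_j=j$ elsewhere. By convex duality there is $\Xi_j$ with $|\Xi_j|\le1$, $\dv\Xi_j=m_j(v_j-\chi_F)$ and $\int|\nabla v_j|=-\int v_j\dv\Xi_j$. For $0\le\phi\le1$, mollification gives $-\int v_j\dv(\phi\,\Xi_j)\le\int\phi\,d|\nabla v_j|$. The same holds for $1-\phi$, so both are equalities.

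Any limit of the $v_j$ equals $\chi_F$ outside $B$, and then also in $B$ by minimality and the coarea formula. Let $\Xi$ be a weak$^*$ limit of the $\Xi_j$. Lower semicontinuity gives $\int\phi\,d\sigma\le-\int_E\ip\Xi{\nabla\phi}$, and mollification gives the opposite inequality. For entire $E$, take a further limit along increasing balls.
\end{proof}

For entire minimizers, \eqref{eq:cal} extends to $\phi\ge0$ with $\phi,\nabla\phi\in L^1$.

\subsection{The heat kernel}

Let $P_s=e^{s\Delta/2}$, with symmetric kernel $p_s(x,y)=p_s(x^{-1}y)$. Derivatives of the kernel act on $y$. The function $p_s$ is the density of $\mathsf B_s=(Z_s,\mathsf A_s)$, where $Z$ is a standard Brownian motion in $\R^{2n}$ and $\mathsf A_s=\int_0^s\ip{JZ}{dZ}$. We denote by $\gamma_s$ the centered Gaussian density with covariance $sI$, in any dimension.

\begin{lemma}\label{lem:kernel}
We have $|T\log p_s|\le\pi/s$, $p_{1/2}\le1$ and $\int p_1^{1/2}\le C^n$. If $|v|=1$ and $a=\ip zv$, the functions
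\[
X_vp_1/p_1+a\qquad\text{and}\qquad X_v^2p_1/p_1-(a^2-1)
\]
have norm at most $C(k)n^{-1/2}$ in $L^k(p_1)$ for every $k<\infty$. The same holds for the right invariant fields.
\end{lemma}

\begin{proof}
Let $\rho=|z|^2/2$. By L\'evy's formula, see~\cite{Gav}, $p_1=(2\pi)^{-n}e^{-\rho}h_\rho(t)$, where $h_\rho$ has Fourier transform $(\lambda/\sinh\lambda)^ne^{-\rho(\lambda\coth\lambda-1)}$. Thus $h_\rho=f^{*n}*m_\rho$, where $f(t)=\frac\pi4\cosh^{-2}(\pi t/2)$ and $m_\rho$ is a probability measure. The first two claims follow from $|f'|\le\pi f$ and $f\le\pi/4$. The third follows from the Cauchy--Schwarz inequality with the weight $e^{\rho/2}(1+t^2)$.

Applying $\de_t$ or $\de_\rho$ to $h_\rho$ amounts to replacing any one factor $f$ by $f'$ or by $-(tf)'$, respectively. Under the law $f$, the quotients $f'/f$ and $(tf)'/f$ have mean zero and finite moments. Averaging over the choice of the factor, $\de_th_\rho/h_\rho$ and $\de_\rho h_\rho/h_\rho$ are conditional expectations of means of $n$ independent centered variables. Their $L^k$ norms are therefore $O(n^{-1/2})$. For second derivatives, use two disjoint blocks of factors. To conclude, let $b=\ip{Jz}v$. Then $a$ and $b$ are standard Gaussian variables, and $X_v\rho=a$, $X_vt=b$, $X_va=1$, $X_vb=0$. For right invariant fields, change the sign of $b$.
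\end{proof}

On $\He^n$ and on $\W$ the following inequalities hold with absolute constants:
\begin{gather}
s|\nabla\log P_sf|^2\le C_0\log\frac1{P_sf}\quad(0\le f\le1),\qquad\quad s|\nabla P_sf|^2\lesssim P_s(f^2),\label{eq:rev}\\
\int\Big|f-\int fp_s\Big|\,p_s\lesssim\sqrt s\int p_s\,d|\nabla f| .\label{eq:cheeger}
\end{gather}
The estimates~\eqref{eq:rev} follow from the reverse logarithmic Sobolev and Poincar\'e inequalities of~\cite[Section~3]{BB}. The Cheeger inequality~\eqref{eq:cheeger} holds in $\He^1$ by~\cite{Li,BBBC}. It passes to products with an absolute loss by~\cite{BH}, and then to $\He^n$ through the multiplication map $(\He^1)^n\to\He^n$, as is done in~\cite{GL} for the logarithmic Sobolev inequality.

The next lemma is an interpolation argument of the kind used in~\cite{Wan}.

\begin{lemma}\label{lem:hyper}
Let $0\le f\le1$, $f\not\equiv0$, and $g=P_rf$. Let $a,b$ be both greater than $1$ or both negative, with $1-1/b=e^{C_0s/(2r)}(1-1/a)$. Then $P_s(g^b)\le(P_sg)^a$.
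\end{lemma}

\begin{proof}
Let $g_u=P_{r+s-u}f$, and let $k(u)$ solve $k'=C_0k(k-1)/(2r)$ with $k(0)=a$, so that $k(s)=b$. By~\eqref{eq:rev},
\[
(\de_u+\tfrac12\Delta)g_u^{k}=g_u^k\big(k'\log g_u+\tfrac12k(k-1)|\nabla\log g_u|^2\big)\le0 .
\]
Hence $g_u^{k(u)}(x\mathsf B_u)$ is a positive supermartingale.
\end{proof}

For an entire minimizer we define the \emph{density}
\[
\Theta(x,s)=\sqrt{2\pi s}\int p_s(x,y)\,d\sigma(y).
\]
It equals $1$ at the boundary points of a vertical half-space. By~\eqref{eq:cal}, Lemma~\ref{lem:kernel} and the semigroup property,
\begin{equation}\label{eq:theta}
\Theta\lesssim\sqrt n,\qquad P_r\Theta(\cdot,s)=\sqrt{s/(s+r)}\;\Theta(\cdot,s+r).
\end{equation}

\section{Improvement of flatness}\label{sec:flat}

In this section all constants depend on $n$. We prove Theorem~\ref{th:flat} by combining De Giorgi's level set iteration with Savin's compactness scheme~\cite{Sav}. Let $D_r$ be the Kor\'anyi disc of $\W$ and let $\mathcal C_r=\{|\xi|<r,\ w\in D_r\}$. We call $E$ \emph{$\delta$-flat} in a set if $\{\xi>\delta\}\subset E\subset\{\xi>-\delta\}$ there.

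\begin{proof}[Proof of Theorem~\ref{th:flat}]
\textit{Step 1: a Caccioppoli inequality}. For a smooth horizontal unit field $N$, Lemma~\ref{lem:cal} gives
\begin{equation}\label{eq:comp}
\int\phi\,(1-\ip\nu N)\,d\sigma=\int_{E^c}\big(\ip{\Xi-N}{\nabla\phi}-\phi\dv N\big).
\end{equation}
Let $E$ be $\delta$-flat in a cylinder and let $\zeta(w)$ be a smooth cutoff. Take $N=e$ and $\phi=\zeta^2(\xi-k)_+$, truncated above the slab. Since $|\Xi-e|^2\le2(1-\ip\Xi e)$, Young's inequality yields
\begin{equation}\label{eq:cacc}
\int\zeta^2(\xi-k)_+(1-\nu_1)\,d\sigma\le2\int_{E^c}(\xi-k)_+^2|\nabla\zeta|^2 .
\end{equation}
By the Gauss--Green formula, the function $a(\xi)=\int\zeta^2\chi_{E^c}\,dw$ has derivative
\begin{equation}\label{eq:aprime}
a'=-\xi_\#(\zeta^2\nu_1\sigma)+\int\chi_{E^c}X_1(\zeta^2)\,dw .
\end{equation}

\step{Step 2: decay of the oscillation} Let $R=R(n)$ be large. We claim that there is $\eta>0$ such that, if $E$ is $\delta$-flat in $\mathcal C_R$ and $\delta$ is small, then $\de E\cap\mathcal C_{1/2}$ lies in a slab $\{c_1\le\xi\le c_2\}$ of width $(2-\eta)\delta$.

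Take $\zeta=1$ on $D_1$, with support in $D_2$. By~\eqref{eq:cacc} with $k=-2\delta$ and by~\eqref{eq:aprime}, the positive variation of $a$ is $O(\delta)$. After possibly replacing $(E,e)$ by $(E^c,-e)$, we may therefore assume $a\le\frac23\int\zeta^2$ for $\xi>0$.

Let $L$ be a large integer. For some $h\in\{2^{-1}\delta,\dots,2^{-L}\delta\}$, the strip $S=\mathcal C_{R/2}\cap\{\delta-h<\xi<\delta-h/2\}$ has $\sigma(S)\le C/L$. By~\eqref{eq:cacc} with $k=\delta-2h$ we have $\int_S|\nu'|^2d\sigma\le Ch^2$. So the slices in $S$ have mean perimeter at most $CL^{-1/2}$. By the Poincar\'e inequality in $\W$, we get $a\le CL^{-1/2}$ at some level of $S$. Thus $a\le C(L^{-1/2}+\delta)$ for $\xi>\delta-h/2$.

Now set $k_i=\delta-(1+2^{-i})h/4$, $r_i=(1+2^{-i})/2$ and $V_i=h^{-1}|E^c\cap\mathcal C_{r_i}\cap\{\xi>k_i\}|$. Let $A=\mathcal C_{(r_i+r_{i+1})/2}\cap\{\xi>k_{i+1}\}$, and let $a_i(\xi)$ be the measure of the slice of $E^c\cap\mathcal C_{r_{i+1}}$. Using intermediate levels and cutoffs, first in~\eqref{eq:cacc} and then in~\eqref{eq:aprime}, we find
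\[
\int_A(1-\nu_1)\,d\sigma\le C^{i+1}h^2V_i,\qquad \sigma(A)+\sup_{\xi>k_{i+1}}a_i\le C^{i+1}V_i .
\]
Hence $\int_A|\nu'|\,d\sigma\le C^{i+1}hV_i$. The Sobolev inequality in $\W$ gives $\int_{k_{i+1}}^\delta a_i^{2n/(2n+1)}d\xi\le C^{i+1}hV_i$, and so $V_{i+1}\le C^{i+1}V_i^{1+1/(2n+1)}$. If $L$ is large and $\delta$ is small, then $V_0$ is small and $V_i\to0$. This proves the claim with $\eta=2^{-L-2}$.

\step{Step 3: the harmonic limit} Let $E_j$ be $\delta_j$-flat in $B_1$, with $0\in\de E_j$ and $\delta_j\to0$. Step~2 can be iterated at all centers, down to radii that tend to zero. Thus, along a subsequence, the sets $\{(\xi/\delta_j,w):(\xi,w)\in\de E_j\}$ converge over a fixed disc, in the Hausdorff sense, to the graph of a continuous function $u$ with $|u|\le1$ and $u(0)=0$.

Suppose that $\psi$ is smooth, $u-\psi$ has a strict local maximum at $w_0$, and $\Delta'\psi(w_0)<0$. Let $f=\xi-\delta_j\psi$ and $N=\nabla f/|\nabla f|$. Near $w_0$ we have $\dv N=-\delta_j\Delta'\psi+O(\delta_j^2)>0$. For a suitable $c_j$, the part of $E_j^c\cap\{f>c_j\}$ over a small neighborhood of $w_0$ has positive measure and stays away from the lateral boundary. For $\phi=(f-c_j)_+$, the right side of~\eqref{eq:comp} is then negative, which is impossible.

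The symmetric argument shows that $u$ is a viscosity solution of $\Delta'u=0$. By comparison with solutions of the Dirichlet problem~\cite{Bon}, $u$ is smooth and $|u(w)-\ip{\nabla u(0)}{z(w)}|\le Cr^2$ on $D_r$. Consequently there is $\rho>0$ such that, for small $\delta$, a minimizer with $0\in\de E$ that is $\delta$-flat in $B_1$ is $\rho^{3/2}\delta$-flat in $B_\rho$, in a direction within $C\delta$ of $e$.

Iteration at each $y$ gives the half-spaces $H_y$ and the H\"older continuity of their normals. By the Whitney extension theorem of~\cite{FSS}, $\de E$ lies locally in the zero set of a $C^1_H$ function $f$ with $X_1f>0$. Each short integral curve of $X_1$ across the slab meets $\de E$, and it meets $\{f=0\}$ only once. So the two sets coincide locally.
\end{proof}

\section{First variation}\label{sec:var}

From now on $E$ is an entire minimizer. The first variation along a horizontal field involves $T\chi_E$, which a priori is not even a measure. We estimate it through Riemannian minimizers pinned to $E$. Approximations of this kind, and test functions built from the vertical part of the normal, are used in~\cite{CKL1,CKL2} for the isoperimetric problem. What matters to us is the factor $n$ below.

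\begin{proposition}\label{prop:var}
We have $T\chi_E=\alpha\sigma$ with $\alpha\in L^2_{\rm loc}(\sigma)$. For every horizontal field $V\in C_c^\infty$,
\begin{equation}\label{eq:var}
\int\big(\dv V-\ip{X_\nu V}{\nu}\big)\,d\sigma=2\int\alpha\ip{J\nu}V\,d\sigma .
\end{equation}
Let $\phi=\ell\psi$, where $\ell,\psi\ge0$ are smooth, $\psi$ has compact support, $|\nabla\ell|\le1/10$ and $|\nabla\phi|\le\psi/10$. Then, for every unit vector $e$,
\begin{align}
n\int\alpha^2\phi^2\,d\sigma&\lesssim\int\psi^2\,d\sigma,\label{eq:al1}\\
n\int\min\{\ell\alpha^2,|\alpha|\}\,\phi^2\,d\sigma&\lesssim\Big(\int|\nu-e|^2\phi^2\,d\sigma\Big)^{1/2}\Big(\int\psi^2\,d\sigma\Big)^{1/2}.\label{eq:al2}
\end{align}
\end{proposition}

\begin{proof}
\textit{Step 1: approximation}. Fix balls $U\Subset U'$ with $\sigma(\de U')=0$. Let $h$ be smooth, negative in the interior of $E$ and positive in the exterior. Let $h_j=(1+j\zeta)h$, where $\zeta\ge0$ is smooth and vanishes exactly on $\overline U$. Consider the metric that makes $X_1,\dots,X_{2n}$ and $X_0=\eps T$ orthonormal, and the perimeter $\mathcal P_\eps(F)=\int_{U'}|(\nabla\chi_F,\eps T\chi_F)|$. Let $F_j$ minimize
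\[
\mathcal P_{\eps_j}(F)+\int_{(F\triangle E)\cap U'}|h_j| .
\]
If $\eps_j\to0$ fast enough, comparison with smooth approximations of $E$ shows that the minimum is at most $\sigma(U')+o(1)$. A limit of the $F_j$ agrees with $E$ outside $U$, so its perimeter is at least $\sigma(U')$. It follows that $F_j\to E$ and that the Riemannian perimeter measures $\sigma_j$ converge to $\sigma$. By a diagonal argument we may also let $\|h\|_{C^1(U)}\to0$.

Write the Riemannian unit normal of $F_j$ as $N=N_H+\eps_jaX_0$, so that $T\chi_{F_j}=a\sigma_j$. The convergence of the perimeters implies $\int\eps_j^2a^2d\sigma_j\to0$ and, for continuous $V$,
\begin{equation}\label{eq:strong}
|N_H-V|^2\sigma_j\rightharpoonup|\nu-V|^2\sigma .
\end{equation}
In $U$, the boundary $\Sigma$ of $F_j$ has mean curvature $\pm h$. It is smooth outside a set of codimension seven, which the usual cutoffs allow us to ignore. Below, the terms containing $h$ or $\eps_j$ are included in $o(1)$.

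\step{Step 2: stability} Let $d$ be the signed Riemannian distance from $\Sigma$, so that $a=Td$. The potential $\mathsf q$ of the Jacobi operator is minus the normal derivative of the Laplacian of $d$. Differentiating $\sum_{i\ge0}(X_id)^2=1$ twice and commuting the fields gives
\[
\mathsf q=\sum_{i,l\ge0}(X_iX_ld)^2-4\ip{JN_H}{\nabla a}.
\]
The antisymmetric part of the matrix $(X_iX_ld)$ is $\pm aJ$, and the matrix annihilates $N$. Its squared norm is thus at least $(2n+2|N_H|^2)a^2$. Since $T$ is a Killing field, $a$ solves the Jacobi equation with right side $\pm Th$.

Let $b=\ell a$ and $\Upsilon=|\nabla^\Sigma b|/\sqrt{1+b^2}$, and let $I$ be the index form. We have
\[
I\big(\phi\sqrt{1+b^2}\big)=I(\phi)+I(\phi b)-\int\phi^2\Upsilon^2d\sigma_j ,
\]
and $I(\phi b)$ equals $\int a^2|\nabla^\Sigma(\phi\ell)|^2d\sigma_j$ up to a term containing $h$. Stability therefore gives
\[
\int\phi^2(\mathsf q+\Upsilon^2)\,d\sigma_j\le\int\psi^2d\sigma_j+\big(\tfrac1{25}+o(1)\big)\int a^2\phi^2d\sigma_j+o(1).
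\]
The field $JN_H$ is tangent to $\Sigma$, and $\ell\nabla a=\nabla b-a\nabla\ell$. Hence
\[
4|\ip{JN_H}{\nabla a}|\le\tfrac45\Upsilon^2+\big(5|N_H|^2+\tfrac15\big)(\ell^{-2}+a^2).
\]
Since $2n-3-\frac15-\frac1{25}>\frac n3$, we obtain
\begin{equation}\label{eq:stab}
\int\phi^2(na^2+\Upsilon^2)\,d\sigma_j\lesssim\int\psi^2d\sigma_j+o(1).
\end{equation}
Taking $\ell$ and $\psi$ to be multiples of one cutoff, we see that $a$ is locally bounded in $L^2(\sigma_j)$. This gives the existence of $\alpha$, and~\eqref{eq:al1} follows by lower semicontinuity.

\step{Step 3: tangential divergences} For a horizontal field $V$, the commutation relations give
\[
\dv_\Sigma V=\dv V-\ip{N(V)}{N_H}-2a\ip{JN_H}V .
\]
We integrate and use~\eqref{eq:strong} and~\eqref{eq:stab} to get~\eqref{eq:var}. Moreover $\dv_\Sigma(JN_H)=\dv(J\nabla d)=-2na$, so
\[
\dv_\Sigma\big(J(N_H-e)\big)=-(2n-2\ip{N_H}e)\,a .
\]
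We multiply by $\phi^2b/\sqrt{1+b^2}$ and integrate by parts:
\[
(2n-2)\int\frac{\ell a^2\phi^2}{\sqrt{1+\ell^2a^2}}\,d\sigma_j\le\int|N_H-e|\,\phi\,(\phi\Upsilon+\psi)\,d\sigma_j+o(1).
\]
The integrand on the left is at least $\phi^2(\sqrt{1+\ell^2a^2}-1)/\ell$, which is convex in $a$. Thus~\eqref{eq:al2} follows from~\eqref{eq:strong} and~\eqref{eq:stab}.
\end{proof}

In particular $\int_{B_r}\alpha^2d\sigma\le C_nr^{Q-3}$, and~\eqref{eq:var} holds for rapidly decreasing fields.

\begin{corollary}\label{cor:alpha}
If $U=P_sf$ with $0\le f\le1$, then
\begin{equation}\label{eq:alU}
ns\int\alpha^2U\,d\sigma\lesssim\int U\big(1+\log\tfrac1U\big)\,d\sigma .
\end{equation}
Let $k\ge4$, $0<\eta,\tau\le1$, $|e|=1$ and $\delta_k=\sqrt s\int|\nu-e|^kp_s(x,\cdot)\,d\sigma$. Then
\begin{gather}
\Theta(x,s)\le1+\eta+Cn^{-1/2}+C(k,\eta)\,\delta_k,\label{eq:thtilt}\\
s\int|\alpha|\,|\nu-e|\,p_s(x,\cdot)\,d\sigma\le C(k)\,\tau^{5/4}(1+\tau^{-k}\delta_k).\label{eq:altilt}
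\end{gather}
\end{corollary}

\begin{proof}
We may assume $s=1$ and $x=0$. Let $\Lambda=1+\log(1/U)$. By~\eqref{eq:rev}, the functions $\phi=\zeta^2\sqrt U$ and $\ell=c\zeta\Lambda^{-1/2}$ are admissible when $\zeta$ is a slowly varying cutoff. Letting $\zeta\to1$ gives~\eqref{eq:alU}.

Write $p=p_1$. For~\eqref{eq:thtilt}, use $1\le(1+\eta)\nu_1+C|\nu-e|^k$, the bound $\int\nu_1p\,d\sigma\le\frac12\int|X_ep|$, and Lemma~\ref{lem:kernel}.

Now take $U=e^{-n}p$, so that $\Lambda\ge n$, and let $m=1+\Theta$. By~\eqref{eq:cal} and~\eqref{eq:rev}, $\int p^{3/4}d\sigma\lesssim\int p^{1/2}\le C^n$. Splitting at $p=e^{-C_1n}$ with $C_1$ large, we deduce $\int\Lambda p\,d\sigma\lesssim nm$. By~\eqref{eq:al2}, the function $\mu=\min\{(n/\Lambda)^{1/2}\alpha^2,|\alpha|\}$ satisfies $\int\mu p\,d\sigma\lesssim(\delta_2m)^{1/2}$. Since $|\alpha|\le\mu+(\Lambda/n)^{1/4}\mu^{1/2}$,
\[
\int|\alpha|p\,d\sigma\lesssim\delta_2^{1/4}m^{3/4}\lesssim\delta_4^{1/8}m^{7/8}.
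\]
Also $\int\alpha^2p\,d\sigma\lesssim m$ by~\eqref{eq:alU}. By H\"older's inequality, $\int|\alpha||\nu-e|p\,d\sigma\lesssim\delta_4^{5/16}m^{11/16}$. Finally, $\delta_4\le\tau^4(m+\tau^{-k}\delta_k)$ and $m\lesssim1+\delta_k$.
\end{proof}

\section{Monotonicity on average}\label{sec:mono}

Our integrands contain derivatives of $p_s(x,y)$ in directions, such as $\nu(y)$ or $\Xi(y)$, that depend on $y$. Lemma~\ref{lem:kernel} controls them only if we integrate first in $x$. For a set $A$, with $U=P_s\chi_A$, and for $\Phi\ge0$ and $k>1$, H\"older's inequality gives
\begin{equation}\label{eq:transfer}
\int_A\Phi(x,y)p_s(x,y)\,dx\le U(y)^{1-1/k}\Big(\int\Phi(x,y)^kp_s(x,y)\,dx\Big)^{1/k}.
\end{equation}
So we need to integrate a power of $U$ smaller than one. Let
\[
\Lambda_k(x,s)=\Big(\int\big|\sqrt s\,\ip{\Xi}{\nabla\log p_s(x,\cdot)}\big|^kp_s(x,\cdot)\Big)^{1/k}.
\]
By~\eqref{eq:cal} we have $\Theta\lesssim\Lambda_1$.

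\begin{lemma}\label{lem:dense}
There is an absolute constant $\kappa\in(0,1)$ with the following property. Let $0\le f\le1$ and $P_Rf\ge\eta$ on $A$. Then, for $s\le R/2$ and $U=P_s\chi_A$,
\[
\int U^{1-\kappa}+\sqrt s\int U^{1-\kappa/2}d\sigma+ns^{3/2}\int\alpha^2U\,d\sigma\lesssim\eta^{-2}\int f,\qquad \int_A\Lambda_k(\cdot,s)^k\le C(k)\,\eta^{-2}\int f .
\]
\end{lemma}

\begin{proof}
Let $g=P_{R-s}f$. Lemma~\ref{lem:hyper} with $a=-1$ gives an absolute $c>0$ such that $P_s(g^{-c})\le1/\eta$ on $A$. Thus $\int Ug^{-c}\le|A|/\eta\le\eta^{-2}\int f$. With $\kappa=c/(1+c)$,
\[
\int U^{1-\kappa}\le\Big(\int Ug^{-c}\Big)^{1-\kappa}\Big(\int g\Big)^\kappa\le\eta^{-2}\int f .
\]
The other bounds follow, in order, from~\eqref{eq:cal} with~\eqref{eq:rev}, from~\eqref{eq:alU}, and from~\eqref{eq:transfer}.
\end{proof}

Define $\Cp(A)=\inf\{\int f+|\nabla f|^2:\chi_A\le f\le1\}$. The next lemma shows that Lemma~\ref{lem:dense} applies to most of a set whose capacity is comparable to its measure.

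\begin{lemma}\label{lem:cap}
If $\chi_A\le f\le1$ and $R\ge1$, then $\int_A\log(1/P_Rf)\le R\int f+|\nabla f|^2$.
\end{lemma}

\begin{proof}
Let $v=\log(P_sf+\delta)$ with $\delta>0$. Then
\[
\frac d{ds}\int f^2v=\frac12\int f^2|\nabla v|^2-\int f\ip{\nabla f}{\nabla v}\ge-\frac12\int|\nabla f|^2 .
\]
Integrate in $s$, let $\delta\to0$, and use $f^2\log(1/f)\le f$.
\end{proof}

We define the \emph{deficit} $\mathcal D$ and the error $\mathcal E$ by
\[
\mathsf a(x,y)=\ip{z(y)-z(x)}{\nu(y)},\qquad \mathcal D(x,s)=\sqrt{\frac\pi{2s}}\int\mathsf a(x,y)^2p_s(x,y)\,d\sigma(y),\qquad s\,\de_s\Theta=\mathcal D+\mathcal E .
\]

\begin{proposition}[Monotonicity]\label{prop:mono}
Let $E_j\subset\He^{n_j}$ be entire minimizers with $n_j\to\infty$, and let $\Cp(A_j)=O(m_j)$. For all $R>1$ and $\eta>0$,
\[
\Big|\Big\{x\in A_j:\int_{1/R}^R|\mathcal E(x,s)|\,\frac{ds}s>\eta\Big\}\Big|=o(m_j).
\]
\end{proposition}

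\begin{proof}
We apply~\eqref{eq:var} to $V=\nabla p$, where $p=p_s(x,\cdot)$. Writing $X_\nu^2$ for $X_v^2$ with $v=\nu(y)$, we get
\[
\mathcal E=\sqrt{\frac{\pi s}2}\int\Big(sX_\nu^2p+p-\frac{\mathsf a^2}s\,p+2s\,\alpha X_{J\nu}p\Big)d\sigma .
\]
If $A$ and $U$ are as in Lemma~\ref{lem:dense}, then~\eqref{eq:transfer}, Lemma~\ref{lem:kernel} and the Cauchy--Schwarz inequality give
\[
\int_A|\mathcal E(\cdot,s)|\lesssim\sqrt s\int\big(n^{-1/2}+\sqrt s\,|\alpha|\big)U^{1-\kappa/4}d\sigma\lesssim n^{-1/2}\eta^{-2}\int f .
\]
By Lemma~\ref{lem:cap} this applies to $A_j$, with constants independent of $j$, once we remove a set whose measure is an arbitrarily small multiple of $m_j$.
\end{proof}

\section{Dimension reduction}\label{sec:red}

We first explain how to extract finite dimensional limits. Let $\Pi$ be the projection onto the first $l$ complex coordinates. The subgroups $\He^l$ and $\He^{n-l}$ commute, and $\mathsf B_r$ is the product of independent Brownian motions in them. Let $\mathsf B'$ be the one in $\He^{n-l}$, let $p^{(l)}$ be the heat kernel of $\He^l$, and let $\bar\chi(x)=\Ex\,\chi_E(x\mathsf B_r')$ for $x\in\He^l$. For $O\subset\R^{2l}$ open and $v\in\R^{2l}$, Fubini's theorem and~\eqref{eq:cheeger} give
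\begin{equation}\label{eq:split}
\begin{aligned}
\int_{\{z\in O\}}\bar\chi(1-\bar\chi)\,p_r^{(l)}&\lesssim\sqrt r\int_{\{\Pi z\in O\}}|\nu-\Pi\nu|\,p_r\,d\sigma,\\
\int_{\{z\in O\}}p_r^{(l)}\,d|X_v\bar\chi|&\le\int_{\{\Pi z\in O\}}|\ip\nu v|\,p_r\,d\sigma .
\end{aligned}
\end{equation}

\subsection{Normals close to a seven dimensional space}

Let $\mathcal R(y,s)$ be the minimum of $\sqrt s\int|\nu-\Pi_F\nu|^2p_s(y,\cdot)\,d\sigma$ over the orthogonal projections $\Pi_F$ onto subspaces $F$ of dimension $7$. It is the sum of the eigenvalues of $\sqrt s\int\nu\otimes\nu\,p_s(y,\cdot)\,d\sigma$ other than the seven largest.

We use the following form of the Euclidean theory~\cite{Mas,Sim,Tam}. Let $k>7$, and let $E_0\subset\R^7$ locally minimize the sum of the perimeter and $\int_{E_0}H$ in a ball of radius $2$, where $\|H\|_{L^k}\le1$. Then in the concentric unit ball $\de E_0$ is of class $C^1$, and its normal has a modulus of continuity that depends only on $k$.

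\begin{lemma}\label{lem:rank}
Let $\theta>1$, $m\ge1$, $k=100m$ and $\Lambda\ge1$. For every sufficiently small $\rho>0$ there are $\tau>0$ and $n_1$ with the following property. If $n\ge n_1$, $\Lambda_k(y,u)\le\Lambda$ and $\mathcal R(y,u)\le\tau$, then
\[
P_{(1-\rho)u}\,\chi_{\{\Theta(\cdot,\rho u)>\theta\}}(y)\le\rho^m .
\]
\end{lemma}

\begin{proof}
Let $y=0$ and $u=1$, and consider a sequence with $n\to\infty$ and $\mathcal R\to0$. It suffices to show that the inequality holds along a subsequence, for $\rho\le\rho_0(\theta,m,\Lambda)$. After rotations we may use a fixed subspace $F$ contained in the first seven complex coordinates. Let $w=\Pi_Fz$, $p=p_1$, and let $\gamma$ be the standard Gaussian density of $F$.

We apply~\eqref{eq:split} with $l=8$. Since $\int p\,d\sigma\le\Lambda$, the functions $\bar\chi$ converge along a subsequence to a characteristic function annihilated by $X_v$ for all $v\perp F$. As $F^\perp$ contains a complex line, the limit is also annihilated by $T$. Hence $\chi_E-\chi_{E_0}(w)\to0$ in $L^1(p)$ for some $E_0\subset F$.

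The conditional expectations given $w$ of $\Pi_F\Xi$ and of $\ip\Xi{\nabla\log p}$ converge weakly to a field $Y$ and a function $h$, with $|Y|\le1$ and $\|h\|_{L^k(\gamma)}\le\Lambda$. Testing $\dv\Xi=0$ with $\phi(w)p$ gives $\dv(\gamma Y)=\gamma h$. By~\eqref{eq:cal} and Lemma~\ref{lem:kernel}, for a test function $\phi$ and a test field $V$ on $F$,
\[
\int\phi(w)p\,d\sigma\to-\int_{E_0}\dv(\phi\gamma Y),\qquad\int\ip{V(w)}\nu p\,d\sigma\to-\int_{E_0}\dv(\gamma V).
\]
The second formula shows that the limit of $w_\#(p\sigma)$ is at least $\gamma|D\chi_{E_0}|$, and the first shows that it is at most $\gamma|D\chi_{E_0}|$. This has two consequences. First, if $\nu_0$ is the normal of $E_0$ and $V$ is continuous, then
\begin{equation}\label{eq:normals}
w_\#\big(|\nu-V|^2p\sigma\big)\rightharpoonup|\nu_0-V|^2\gamma|D\chi_{E_0}| .
\end{equation}
Second, $Y$ calibrates $E_0$. So $E_0$ locally minimizes the sum of the perimeter and $\int_{E_0}H$, where $H=\dv Y=h+\ip wY$.

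Let $W^2=10m\log(1/\rho)$. The $L^k$ norm of $H$ on $\{|w|<W+3\}$ is at most $C\rho^{-1/10}$, with $C=C(m,\Lambda)$. For small $\rho$ the Euclidean theorem thus applies at the scale $\rho^{1/4}$. Given $\eta>0$, a partition of unity yields a field $V$ on $F$ with $|V|\le1$, $|DV|\le C\rho^{-1/4}$, and $\ip V{\nu_0}\ge1-\eta$ on $\de E_0\cap\{|w|\le W+1\}$. For every $x$, Lemma~\ref{lem:kernel} gives
\[
\sqrt{2\pi\rho}\int\ip V\nu p_\rho(x,\cdot)\,d\sigma\le\sqrt{\frac{\pi\rho}2}\int|\dv(Vp_\rho(x,\cdot))|\le1+C\rho^{1/4}+o(1).
\]
Fix $\eta$ with $(1-\eta)\theta>1$, and let $G=(1-\eta-\ip V\nu)_+$. If $\rho$ is small and $\Theta(x,\rho)>\theta$, then $\int Gp_\rho(x,\cdot)\,d\sigma\ge c(\theta)$. By Markov's inequality, the quantity to be estimated is at most $C\int Gp\,d\sigma$. The part of this integral over $\{|w|\le W\}$ tends to zero, by~\eqref{eq:normals} applied to a continuous extension of $\nu_0$. By~\eqref{eq:cal}, the rest is at most $C\Lambda e^{-W^2/5}=C\Lambda\rho^{2m}$.
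\end{proof}

\subsection{Growth of the sets of high density}

The next proposition says that a set where the density exceeds one spreads at least like a neighborhood of a set of codimension $8$. The choice of scale in Step~2 is related to the local entropy averages of~\cite{HS}.

\begin{proposition}\label{prop:red}
Let $3<d<4$ and $\theta_1>1$, and let $K$ be sufficiently large. There is no sequence of entire minimizers with $n\to\infty$, numbers $\theta\ge\theta_1$, and sets $A,\Omega$ with $0<|A|<\infty$, such that $\Theta(\cdot,1)>\theta$ on $A$ and
\begin{gather}
|\Omega\cap\{\Theta(\cdot,s)>\lambda\theta\}|\le4\max\{1,s^d\}\,\lambda^{-K}|A|\qquad\text{for }s>0,\ \lambda\ge1-K^{-1/2},\label{eq:hyp1}\\
P_r\chi_{\Omega^c}\le1/n\quad\text{on }A\qquad\text{for }r\le n.\label{eq:hyp2}
\end{gather}
\end{proposition}

\begin{proof}
Suppose that such a sequence exists. The symbol $o(1)$ refers to $n\to\infty$ with $K$ fixed. Let $x_0$ be uniformly distributed in $A$, let $x_r=x_0\mathsf B_r$, and let $U_r=P_r\chi_A$. Then $x_r$ has density $U_r/|A|\le1/|A|$, and
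\begin{equation}\label{eq:mart}
\Ex\big[U_s(x_s)/U_r(x_r)\big]=1\qquad\text{for }0<r<s.
\end{equation}

\step{Step 1: the density is almost constant} Let $f=(\Theta(\cdot,1-1/K)/\theta-1+2/K)_+\chi_\Omega$. By~\eqref{eq:hyp1}, $\int f+f^2\lesssim|A|$. By~\eqref{eq:theta} and~\eqref{eq:hyp2}, $P_{1/K}f\ge1/(2K)$ on $A$. Hence $\Cp(A)=O(|A|)$.

Likewise $\Cp(\{U_r\ge\eta\})=O(|A|)$ for fixed $r,\eta>0$. By Lemmas~\ref{lem:cap} and~\ref{lem:dense}, $\Pb(U_r(x_r)<\eta)\to0$ as $\eta\to0$, uniformly along the sequence. So Proposition~\ref{prop:mono} shows that, at $x_0$ and at $x_r$, the integral of $|\mathcal E|$ over any fixed range of scales tends to zero in probability.

For $s\ge1$ let $Y_{r,s}=\Theta(x_r,s)/\theta-1$. Monotonicity at $x_0$ and~\eqref{eq:theta} give $\Ex Y_{r,s}\ge-r/s-o(1)$. By~\eqref{eq:hyp1}, the $L^2$ norm of $(Y_{r,s})_+\chi_\Omega(x_r)$ is at most $C\log(2s)/K$. The event $x_r\notin\Omega$ contributes $o(1)$ to $\Ex|Y_{r,s}|$. Therefore
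\begin{equation}\label{eq:const}
\Ex|Y_{r,s}|\lesssim r/s+\log(2s)/K+o(1).
\end{equation}

\step{Step 2: choice of a scale} Let $\eta=(4-d)/10$, $I=\lfloor K^{1/4}\rfloor$ and $L=2^I$. The two bounds that led to~\eqref{eq:const} show that $Y_{L,KL}>-\eta I/K$ with probability at least $c\eta^2$. By~\eqref{eq:hyp1}, this event confines $x_L$, up to probability $o(1)$, to a set of measure at most $4K^dL^{d+2\eta}|A|$. Put $h_i=-\log_2U_{2^i}(x_{2^i})\ge0$. For large $K$, the event $G=\{h_I\le(d+3\eta)I\}$ then has probability at least $c(d)$.

By~\eqref{eq:mart}, $\Ex(h_i-h_{i'})_+\le2$ for $i<i'$. For $1\le l\le I$, telescoping gives
\[
\Ex\Big[\sum_{i=0}^{I-l}(h_{i+l}-h_i)_+\,\Big|\,G\Big]\le\big(l(d+3\eta)+C(d)\big)I .
\]
Let $M$, $1/\rho$ and $R$ be large powers of $2$. They will be fixed in this order, and before $K$. We use the last estimate for the three corresponding values of $l$, and we apply Markov's inequality with $i$ chosen at random. We find $\epsilon>0$ and $C_1\ge1$, depending only on $d$, and a scale $s=2^i$ with $\max\{R,1/\rho\}\le s\le L/M$, such that the following event $\mathfrak G$ has probability at least $20\epsilon$. We write it after a dilation that makes $s=1$, with $r=1/R$ and $d'=d+6\eta<4$:
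\begin{equation}\label{eq:event}
U_r(x_r)\le R^{d'}U_1(x_1),\qquad U_\rho(x_\rho)\le\rho^{-C_1}U_1(x_1),\qquad U_1(x_1)\le M^{C_1}U_M(x_M).
\end{equation}
At all scales used below, the middle term of~\eqref{eq:const} is $O(K^{-3/4})$, and we may assume that it is less than $1/R$.

\step{Step 3: bounds for the calibration and the deficit} For $l\in\mathbb Z$, let $f_l$ be the characteristic function of $\{M^{-C_1}2^l\le U_M\le2^{l+1}/\epsilon\}$, and let
\[
A_l=\{2^l\le U_1<2^{l+1}\}\cap\{P_{M-1}f_l\ge\epsilon\}.
\]
By~\eqref{eq:mart} and~\eqref{eq:event}, on $\mathfrak G$ we have $x_1\in\bigcup_lA_l$ except with probability $2\epsilon$. Also $\sum_l2^l\int f_l\le C(d,M)|A|$. Let $k=100(C_1+1)$. We apply Lemma~\ref{lem:dense} to each $A_l$ and sum with weights $2^l$. This gives $\Lambda=\Lambda(d,M)$ such that, for each $u\le M/4$,
\begin{equation}\label{eq:Lam}
\Lambda_k(x_1,u)\le\Lambda\quad\text{on $\mathfrak G$, except with probability }3\epsilon .
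\end{equation}
If $M$ is large, \eqref{eq:const} gives $\Theta(x_1,M/4)\ge\theta/2$ except with probability $\epsilon$. Hence $\theta\lesssim\Lambda$.

By Step~1, $\int_1^4\mathcal D(x_r,s)\,ds\le C/R$ outside an event of probability $\epsilon$ that depends only on $x_r$. From here on, constants do not depend on $R$ or $K$. For $v\in[\rho,2\rho]$, define $u\in[1,2]$ by $(1-M\rho)u=1-v$, and set
\[
\mathcal Q(y,x)=\int\mathsf a(x,y')^2p_u(y,y')\,d\sigma(y').
\]
Then $\Ex[\mathcal Q(x_1,x_r)\,|\,x_r]\lesssim\mathcal D(x_r,1-r+u)$. So we can fix $v$ such that
\begin{equation}\label{eq:Q}
\mathcal Q(x_1,x_r)\le C_2/R\quad\text{except with probability }2\epsilon .
\end{equation}

\step{Step 4: the normals span eight directions} Let $\theta'=(1+\theta_1)/2$. If $M=M(d,\theta_1)$ is large, \eqref{eq:const} and~\eqref{eq:mart} show that, except with probability $2\epsilon$,
\[
\Theta(x_v,M\rho u)>\theta'\qquad\text{and}\qquad U_v(x_v)\le U_\rho(x_\rho)/\epsilon .
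\]
On the part of $\mathfrak G$ where this holds, the pair $(x_v,x_1)=(x,y)$ has density at most
\[
\epsilon^{-1}\rho^{-C_1}\,p_{1-v}(x,y)\,U_1(y)/|A| .
\]
We apply Lemma~\ref{lem:rank} with $\theta'$, with $m=C_1+1$, and with $M\rho$ in place of $\rho$. It provides $\tau>0$ such that, on this part of $\mathfrak G$, the conditions $\Lambda_k(x_1,u)\le\Lambda$ and $\mathcal R(x_1,u)\le\tau$ hold together with probability at most $\epsilon^{-1}\rho^{-C_1}(M\rho)^{C_1+1}$. This is less than $\epsilon$ for small $\rho$. In view of~\eqref{eq:Lam} and~\eqref{eq:Q},
\begin{equation}\label{eq:lower}
\Pb\big(\mathfrak G\cap\{\mathcal R(x_1,u)>\tau\}\cap\{\mathcal Q(x_1,x_r)\le C_2/R\}\big)\ge\epsilon .
\end{equation}

\step{Step 5: conclusion} Fix $y$ with $\mathcal R(y,u)>\tau$. The function $\mathcal Q(y,x)$ is a nonnegative quadratic polynomial in $z(x)$, with matrix $\mathsf M=\int\nu\otimes\nu\,p_u(y,\cdot)\,d\sigma$. List the eigenvalues of $\mathsf M$ in decreasing order and group them by the index modulo $8$. Each of the eight groups has sum at least $c\tau$. Under $p_{1-r}(\cdot,y)$ the vector $z(x)$ is Gaussian, so
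\[
\int e^{-R\mathcal Q(y,x)}p_{1-r}(x,y)\,dx\le\det(\mathrm{Id}+R\mathsf M)^{-1/2}\le(c\tau R)^{-4}.
\]
By the first inequality in~\eqref{eq:event}, on $\mathfrak G$ the pair $(x_r,x_1)$ has density at most $R^{d'}p_{1-r}(x,y)U_1(y)/|A|$. The probability in~\eqref{eq:lower} is thus at most $CR^{d'-4}$. For large $R$ this is a contradiction.
\end{proof}

\section{Flatness numbers}\label{sec:beta}

The threshold in Theorem~\ref{th:flat} depends on $n$, so it cannot be combined directly with Section~\ref{sec:red}. We now prove a decay estimate with an absolute threshold. Define
\[
D(x,s;H)=\frac1{3s}\int_s^{4s}P_r\big|P_s(\chi_E-\chi_H)\big|(x)\,dr,\qquad\beta(x,s)=\inf_HD(x,s;H),
\]
where $H$ ranges over the vertical half-spaces. By~\eqref{eq:rev}, $|\nabla\beta(\cdot,s)|\lesssim s^{-1/2}$.

The function $P_s\chi_H$ is the Gaussian distribution function evaluated at $\ell_H/\sqrt s$. Let $s\le r\le4s$ and $\delta=|e_H-e_{H'}|+|\ell_H(x)-\ell_{H'}(x)|/\sqrt s$. A computation in the plane spanned by the two normals gives
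\begin{equation}\label{eq:planes}
e^{-\ell_H(x)^2/s}\min\{1,\delta\}\lesssim P_r\big|P_s(\chi_H-\chi_{H'})\big|(x)\lesssim\delta .
\end{equation}

\subsection{A weak type norm}

\begin{lemma}\label{lem:apriori}
For $s>0$ and $0<\lambda\le1$ we have $\lambda^4\,|B_1\cap\{\beta(\cdot,s)>\lambda\}|\le C_ns$.
\end{lemma}

\begin{proof}
Constants in this proof depend on $n$. For $r\le1$, let $\varrho$ be the uniform probability density on the Euclidean ball of radius $Cr$, and let $\chi_r(x)=\int\chi_E(g^{-1}x)\varrho(g)\,dg$. By Proposition~\ref{prop:var}, $E$ has locally bounded Euclidean perimeter, so $\|\chi_r-\chi_E\|_{L^1_{\rm loc}}\le Cr$. For a fixed large cutoff $\phi$, \eqref{eq:cal} gives $\int\phi|\nabla\chi_r|\ge\int\phi\,d\sigma-Cr$. Now $\nabla\chi_r(x)=\int\nu(y)\varrho(xy^{-1})\,d\sigma(y)$. If $e(x)$ is the direction of this vector, then
\[
\iint\phi(x)\,|\nu(y)-e(x)|^2\varrho(xy^{-1})\,d\sigma(y)\,dx\le Cr .
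\]
For $x_0\in B_1$ there is a set of points $x$, of measure at least $cr^{2n+1}$, such that $\varrho(xy^{-1})\ge cr^{-2n-1}$ for all $y\in B_r(x_0)$. It follows that
\[
\int_{B_1}\Big(r^{1-Q}\min_{|e|=1}\int_{B_r(x_0)}|\nu-e|^2d\sigma\Big)dx_0\le Cr^2 .
\]
So the quantity in parentheses is small outside a set of measure $Cr^2$. Where it is small, the height bound and Theorem~\ref{th:flat} give $H$ such that $|(E\triangle H)\cap B_\rho(x_0)|\le C\rho^Q(\rho/r)^{1/2}$ for all $\rho>0$. Hence $\beta(x_0,s)\le C(\sqrt s/r)^{1/2}$. Choose $r=C\lambda^{-2}\sqrt s$. If this exceeds $1$, the claim is trivial.
\end{proof}

For the rest of the paper we fix
\[
3<d<4,\qquad q=2000,\qquad k=q+3,\qquad\omega(s)=s^d+\varsigma s,
\]
where $0<\varsigma\le1$. No constant will depend on $\varsigma$. For $L\ge1$ we have $L\omega(s)\le\omega(Ls)\le L^d\omega(s)$. By Lemma~\ref{lem:apriori}, the number
\begin{equation}\label{eq:N}
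\mathcal N=\sup_{R\ge1,\ s>0,\ 0<\lambda\le1}\frac{\lambda^q\,|B_R\cap\{\beta(\cdot,s)>\lambda\}|}{2^R\,\omega(s)}
\end{equation}
is finite. Our aim is to bound it independently of $\varsigma$ and $E$.

\subsection{Estimates for the normal}

For $\sigma$-a.e.\ $y$, let $\beta^*(y,s)=D(y,s;H_y)$, where $H_y$ is the tangent half-space.

\begin{lemma}\label{lem:chain}
For $s\le1\le R$ we have $\sqrt s\int_{B_R}\beta^*(y,s)^{q+2}d\sigma(y)\lesssim2^R\mathcal N\omega(s)$.
\end{lemma}

\begin{proof}
Let $s_i=2^{-i}s$. We claim that $\beta^*(y,s)\lesssim\sum_{i\ge0}\beta(y,s_i)$. We may assume that the sum is small. Choose $H_i$ such that the numbers $\beta_i=D(y,s_i;H_i)$ have almost the same sum, and let $u_i=|\ell_{H_i}(y)|/\sqrt{s_i}$. Since $\beta^*(y,s_i)\to0$, \eqref{eq:planes} gives $u_i\to0$ and $e_{H_i}\to\nu(y)$.

By Jensen's inequality, the mean of $P_r|P_{s_i}(\chi_{H_i}-\chi_{H_{i+1}})|(y)$ over $r\in[s_i,3s_i/2]$ is at most $C(\beta_i+\beta_{i+1})$. If $u_{i+1}\le1$, then~\eqref{eq:planes} gives
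\[
|e_{H_i}-e_{H_{i+1}}|+(u_i-u_{i+1})_+\lesssim\beta_i+\beta_{i+1}.
\]
Downward induction yields $u_0+|e_{H_0}-\nu(y)|\lesssim\sum_i\beta_i$, and the claim follows from~\eqref{eq:planes}.

By~\eqref{eq:cal} and~\eqref{eq:N},
\[
\sqrt s\int_{B_R}\beta(\cdot,s_i)^{q+2}d\sigma\lesssim2^{i/2}\int_{B_{R+1}}\beta(\cdot,s_i)^{q+1}\lesssim2^{-i/2}\,2^R\mathcal N\omega(s).
\]
We conclude by Minkowski's inequality.
\end{proof}

To compare the heat kernels of $\He^n$ and $\W$, we spread them in the variable $t$. For $r\le1$ and $v\in\R^{2n}$, let $m_v(Z)=\sup_{u\le r}\big(|\ip{Z_u}v|+|\ip{JZ_u}v|\big)$. Define $\tilde p_r$ and $\Gamma_r\ge1$ by
\begin{align*}
\tilde p_r(z,t)&=\tfrac12\gamma_r(z)\,\Ex\big[e^{-|t-\mathsf A_r|}\,\big|\,Z_r=z\big],\\
\Gamma_r(z,t;v)\,\tilde p_r(z,t)&=\tfrac12\gamma_r(z)\,\Ex\big[(1+m_v(Z))\,e^{-|t-\mathsf A_r|}\,\big|\,Z_r=z\big].
\end{align*}
Thus $\tilde p_r$ is an average of vertical translates of $p_r$, and $p_1\lesssim\tilde p_1$ by Lemma~\ref{lem:kernel}. For $|v|=1$, each moment of $\Gamma_r(\cdot\,;v)$ under $\tilde p_r$ is bounded independently of $n$. Set
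\[
\mathcal T_1(x,r;e)=\int\big(|\nu(y)-e|\,\Gamma_r(x^{-1}y;\nu(y))\big)^k\,\tilde p_r(x^{-1}y)\,d\sigma(y).
\]
Let $\mathcal T_S(x,r;e)$ be the same quantity, computed after dilating $E$ and $x$ by $S^{-1/2}$.

\begin{lemma}\label{lem:tilt}
For each $S\le1$ there is a Borel field of unit vectors $e(x)$ such that, for all $r\le1\le R$,
\[
\int_{B_R}\mathcal T_S(x,r;e(x))\,dx\lesssim2^R(\mathcal N+C_n)\,\omega(S).
\]
\end{lemma}

\begin{proof}
We first work in units where $S=1$. Let $M$ be a large absolute constant, and set
\[
g_H(x)=\frac1M\int_M^{2M}P_u\big|P_M(\chi_E-\chi_H)\big|(x)\,du .
\]
Let $e(x)$ be a limit of the normals along a minimizing sequence for $H\mapsto g_H(x)$, chosen measurably. Fix $y$ and let $g=g_{H_y}$. By~\eqref{eq:planes},
\[
|\nu(y)-e(x)|\lesssim e^{\ell_{H_y}(x)^2/M}g(x).
\]
We have $g=P_Mf$ with $0\le f\le1$, so $|T\log g|\le\pi/M$. Also $P_rg(y)\le3\beta^*(y,M)$. For large $M$, Lemma~\ref{lem:hyper} then bounds the norm of $g$ in $L^{4k}(\tilde p_r(x^{-1}y)\,dx)$ by $C\beta^*(y,M)^{1-1/k}$. Under this measure $\ell_{H_y}$ is a centered Gaussian variable of variance $r$. H\"older's inequality gives
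\[
\int\big(|\nu(y)-e(x)|\,\Gamma_r(x^{-1}y;\nu(y))\big)^k\,\tilde p_r(x^{-1}y)\,dx\lesssim\beta^*(y,M)^{q+2}.
\]
We return to the original units and integrate over $y\in B_{R+1}$. We use Lemma~\ref{lem:chain} if $MS\le1$, and the bound $\sigma(B_{R+1})\le C_n2^R$ otherwise. By the decay of the kernel, the pairs $x\in B_R$, $y\notin B_{R+1}$ contribute at most $C_n2^RS^4$.
\end{proof}

\subsection{Harmonic approximation}

\begin{proposition}\label{prop:harm}
There is an absolute constant $\tau_0>0$ with the following property. If $\tau\le\tau_0$ and $\int_0^1\mathcal T_S(x,r;e)\,dr\le\tau^k$ for some unit vector $e$, then $\beta(x,\tau^{0.01}S)\le\tau^{1.002}$.
\end{proposition}

\begin{proof}
Let $x=0$, $S=1$, $s=\tau^{0.01}$, and write $\mathcal T(r)=\mathcal T_1(0,r;e)$. We use $\lessapprox$ for inequalities that hold up to a fixed power of $L=\log(1/\tau)$. Choose $r_0\in[L^{-2},2L^{-2}]$ with $\mathcal T(r_0)\lessapprox\tau^k$. Gaussian tails of size $e^{-c/r_0}$ are smaller than any power of $\tau$, and we call such terms negligible.

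Let $s_1\in[2s,5s]$, let $|F|\le1$, and put $\Psi=P_s(Fp_{s_1-s})$. It suffices to find $H$, independent of $s_1$ and $F$, such that
\begin{equation}\label{eq:goal}
\Big|\int(\chi_E-\chi_H)\Psi\Big|\lessapprox\tau^{1.003}.
\end{equation}
Let $P^\W$ be the heat semigroup of $\W$, acting on the coordinate $w$. For $s_1\le r\le r_0$ let $G_r=P^\W_{r-s_1}\Psi$.

\step{Step 1: bounds for $G_r$} We claim that on $\{z_1^2+z_2^2\le1\}$, for $|v|=1$,
\begin{equation}\label{eq:G}
|G_r|+|X_1G_r|\lesssim s^{-3}\tilde p_r,\qquad|X_vG_r|\lesssim s^{-3}\,\Gamma_r(\cdot\,;v)\,\tilde p_r .
\end{equation}
Let $\hat Z$ be the path $Z$ with its first coordinate frozen after time $s_1$, and let $\hat{\mathsf B}$ be its horizontal lift. Then $\int\phi\,G_r=\Ex[F(\hat{\mathsf B}_{s_1-s})\phi(\hat{\mathsf B}_r)]$. Shift the path by a multiple of $v$ that grows linearly from $0$ to $1$ on $I=[s_1-s,s_1-s/2]$ and is constant afterwards. If $\mathsf D$ is the derivative along this shift and $\bar Z$ is the mean of $Z$ over $I$, then
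\[
(X_v\phi)(\hat{\mathsf B}_r)=\mathsf D\big(\phi(\hat{\mathsf B}_r)\big)+2\ip{J(\hat Z_r-\bar Z)}v\,(T\phi)(\hat{\mathsf B}_r).
\]
We integrate the first term by parts with the Cameron--Martin formula. For the second we use that the increment over $[s_1-s/2,s_1]$ has law $p_{s/2}$, with $|T\log p_{s/2}|\le2\pi/s$. Thus $|G_r|+s|X_vG_r|\lesssim g$, where $g$ is the density of $\hat{\mathsf B}_r$ weighted by
\[
1+|\ip{Z_{s_1-s/2}-Z_{s_1-s}}v|+|\ip{J(\hat Z_r-\bar Z)}v| .
\]
For the same reason $|Tg|\le2\pi g/s$. So $g$ is at most $C/s$ times its convolution in $t$ with $e^{-|t|}$.

Now split the paths into the first complex coordinate and the remaining part $Z'$, whose area is $\mathsf A'$. Condition on an endpoint with $z_1^2+z_2^2\le1$. For both $Z$ and $\hat Z$, the supremum and the area of the first part have bounded exponential moments of order $4$, because $r$ is small. Hence $\Gamma_r\tilde p_r$ is comparable to
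\begin{equation}\label{eq:compar}
\gamma_r(z)\,\Ex\big[(1+m_v(Z'))\,e^{-|t-\mathsf A'_r|}\,\big|\,Z'_r=z'\big],
\end{equation}
and $g$ is at most $Cs^{-3/2}$ times this expression. The case $v=0$ describes $\tilde p_r$. Since $m_e(Z')=0$, we get~\eqref{eq:G}.

\step{Step 2: the mean value property} Let $\zeta(z_1,z_2)$ be a cutoff supported in the unit disc and equal to $1$ on the disc of radius $1/2$. Put $\psi=\zeta G_r$. Formula~\eqref{eq:var} with $V=\psi e$ reads
\[
-\int_E\Delta'\psi=\int X_{\nu'}\psi\,d\sigma=\int\big((1-\nu_1)(X_\nu\psi+X_1\psi)-2\alpha\psi\ip{J\nu}e\big)\,d\sigma .
\]
Here $1-\nu_1=|\nu-e|^2/2$ and $|\ip{J\nu}e|\le|\nu-e|$. Moreover $|\nu-e|^2\Gamma_r\le\tau^2+\tau^{2-k}(|\nu-e|\Gamma_r)^k$. We use~\eqref{eq:G}, together with~\eqref{eq:thtilt} and~\eqref{eq:altilt} averaged over vertical translations, and find
\[
\Big|\int_E\Delta'(\zeta G_r)\Big|\lesssim s^{-4}\tau^{5/4}\big(1+\tau^{-k}\mathcal T(r)\big).
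\]
We have $\de_rG_r=\frac12\Delta'G_r$. The commutator of $\zeta$ with $\Delta'$ involves only $G_r$ and $X_2G_r$ on $\{\zeta\ne1\}$, and these are negligible in $L^1$ by the bound in terms of $g$. Integration in $r$ gives
\begin{equation}\label{eq:mean}
\Big|\int_E\Psi-\int_EG_{r_0}\Big|\lesssim\tau^{1.2}.
\end{equation}

\step{Step 3: a thin slab} Let $K(w)$ be the heat kernel of $\W$ at time $r_0$. Let $\tilde K$ be its product with a cutoff in $z_2$, supported in $\{|z_2|\le1/2\}$ and equal to $1$ on $\{|z_2|\le1/4\}$. We work on the interval $|\xi|<2\sqrt{r_0}$, where $\tilde K\lessapprox\tilde p_{r_0}$ by~\eqref{eq:compar} and Lemma~\ref{lem:kernel}. Set
\[
a(\xi)=\int\chi_E\tilde K\,dw,\qquad b=\min\{a,1-a\},\qquad\tilde\sigma=\xi_\#(\tilde K\sigma).
\]
By~\eqref{eq:thtilt}, $\tilde\sigma$ has mass $\lessapprox1$. We apply~\eqref{eq:cheeger} on the slices and split according to whether $|\nu-e|\le\tau^{0.999}$. For every Borel set $I$ of levels,
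\begin{equation}\label{eq:slices}
\int_Ib\,d\xi\lessapprox\tau^{0.999}\,\tilde\sigma(I)+\tau^3 .
\end{equation}
The function $X_1\tilde K=-2z_2T\tilde K$ has mean zero on each slice, and $|X_1\tilde K|\lessapprox\tilde K$. By the Gauss--Green formula, $a'-\tilde\sigma$ is therefore the sum of a measure of mass $\lessapprox\tau^2$ and a function of modulus $\lessapprox b$. In particular, the negative variation of $a$ is small. So there is a level $c$, possibly an endpoint, such that $|a-\chi_{\{\xi>c\}}|\le2b$.

Let $\delta=\tau^{0.998}$, $I_i=\{|\xi-c|>i\delta,\ |\xi|<2\sqrt{r_0}-i\delta\}$ and $V_i=\int_{I_i}b$. Testing $a'$ with a cutoff between $I_{i+1}$ and $I_i$ gives $\tilde\sigma(I_{i+1})\lessapprox V_i/\delta+\tau^2$. By~\eqref{eq:slices},
\[
V_{i+1}\lessapprox\tau^{0.001}V_i+\tau^{2.9}.
\]
After a bounded number of steps, $V_i\le\tau^2$. Thus, with $H_0=\{\xi>c\}$ and $\Sigma=\{|\xi-c|\le C\delta\}$,
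\begin{equation}\label{eq:slab}
\int_{\{|\xi|\le\sqrt{r_0}\}\setminus\Sigma}|\chi_E-\chi_{H_0}|\,K\lesssim\tau^2 .
\end{equation}

\step{Step 4: Taylor expansion} Let $\mathsf W$ be the Brownian motion of $\W$. The slice $p_{s_1}(\xi,\cdot)$ is $\gamma_{s_1}(\xi)$ times the law of $\mathsf W_{s_1}(0,t_\xi)$. Here $t_\xi$ is a quadratic functional of the first complex coordinate of the path, and $\Ex|t_\xi|\lesssim s+|\xi|\sqrt s$. Since $|\Psi|\le p_{s_1}$, the function $|G_{r_0}(\xi,\cdot)|$ is at most $\gamma_{s_1}(\xi)$ times the law of $\mathsf W_{r_0}(0,t_\xi)$. On the event $|t_\xi|\le r_0$, this law has density at most $e^\pi K$ by Lemma~\ref{lem:kernel}. The complementary event and the region $|\xi|>\sqrt{r_0}$ are negligible.

Step~1 gives $\int|\de_\xi\Psi|\,dw\lesssim s^{-2}$ on every slice, and $\de_\xi$ commutes with $P^\W$. Also $\int_{H_0}\Psi=\int_{H_0}G_{r_0}$. Define $f(w)=\int(\chi_E-\chi_{H_0})\chi_\Sigma\,d\xi$, so that $|f|\lesssim\delta$. We use~\eqref{eq:mean} and~\eqref{eq:slab}, and we freeze $\xi=c$ in $\Sigma$ at a cost $O(\delta^2s^{-2})$. This gives
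\begin{equation}\label{eq:freeze}
\int(\chi_E-\chi_{H_0})\Psi=\int f_{s_1}\Psi(c,\cdot)\,dw+O(\tau^{1.2}),\qquad\text{where } f_u=P^\W_{r_0-u}f .
\end{equation}

For $u\le r_0/2$, \eqref{eq:rev} and Lemma~\ref{lem:kernel} give $|\nabla f_u|+|Tf_u|+|\nabla Tf_u|\lessapprox\delta$, with gradients taken in $\W$. By the commutation relations, $|(\de_u+\frac12\Delta')\nabla f_u|\le2|\nabla Tf_u|$. We use Duhamel's formula and the second inequality of~\eqref{eq:rev}, summed over the components. For $u\le s_1$ this gives $|\nabla^2f_u|\lessapprox\delta$ in the Hilbert--Schmidt norm.

By It\^o's formula, $\|\nabla f_u(\mathsf W_u)-\nabla f_0(0)\|_{L^2}\lessapprox\delta\sqrt s$ for $u\le s_1$. Let $\mathsf l=f_0(0)+\ip{\nabla f_0(0)}z$. A second use of It\^o's formula gives $\|(f_{s_1}-\mathsf l)(\mathsf W_{s_1})\|_{L^2}\lessapprox\delta s$. Hence
\[
\int|f_{s_1}-\mathsf l|\,|\Psi(c,\cdot)|\,dw\lessapprox\gamma_{s_1}(c)\,\delta\,(s+\Ex|t_c|)\lesssim\delta\sqrt s=\tau^{1.003}.
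\]
Finally let $H=\{\xi>c-\mathsf l\}$, which depends neither on $s_1$ nor on $F$. Outside a negligible Gaussian tail we have $|\mathsf l|\lessapprox\delta$. Freezing $\xi$ as before gives $\int(\chi_H-\chi_{H_0})\Psi=\int\mathsf l\,\Psi(c,\cdot)\,dw+O(\tau^{1.2})$. Together with~\eqref{eq:freeze}, this proves~\eqref{eq:goal}.
\end{proof}

\section{Size of the singular set}\label{sec:end}

We can now prove the quantitative form of Theorem~\ref{th:main}.

\begin{theorem}\label{th:weak}
For every $d\in(3,4)$ there is $n_0$ with the following property. If $n\ge n_0$ and $E\subset\He^n$ is an entire minimizer, then
\[
|B_1\cap\{\beta(\cdot,s)>\lambda\}|\le C_n\,\lambda^{-q}s^d\qquad\text{for all }s>0,\ 0<\lambda\le1 .
\]
\end{theorem}

\begin{proof}
It suffices to prove that $\mathcal N\le C_n$ and to let $\varsigma\to0$.

\step{Step 1: large densities are rare} We claim that, for $\theta_1>1$, $\eta>0$ and $n\ge n(\theta_1,\eta)$,
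\begin{equation}\label{eq:rare}
|B_R\cap\{\Theta(\cdot,s)>\theta_1^3\}|\le2^R(\eta\mathcal N+C_n)\,\omega(s)\qquad\text{for all }R\ge1,\ s>0.
\end{equation}
By~\eqref{eq:thtilt} and Lemma~\ref{lem:tilt} with $r=1$, for large $n$ we have
\begin{equation}\label{eq:rare0}
|B_R\cap\{\Theta(\cdot,s)>\theta_1\}|\le C(\theta_1)\,2^R(\mathcal N+C_n)\,\omega(s).
\end{equation}
For $s>1$ this is trivial. Let $K$ be large, and let
\[
\mathcal M=\sup_{R\ge1,\ s>0,\ \theta\ge\theta_1}\frac{\theta^K\,|B_R\cap\{\Theta(\cdot,s)>\theta\}|}{2^R\,\omega(s)} .
\]
It is finite by~\eqref{eq:rare0} and~\eqref{eq:theta}. Choose $(R,s,\theta)$ that attains at least $\mathcal M/2$, and let $s_n>0$ be very small in terms of $n$.

If $s\ge s_n$, then $\mathcal M\le C_n$. If $s<s_n$ and $\theta>\theta_1^2$, we dilate $A=B_R\cap\{\Theta(\cdot,s)>\theta\}$ and $\Omega=B_{R+1}$ by $s^{-1/2}$. They then satisfy~\eqref{eq:hyp1} and~\eqref{eq:hyp2}, and Proposition~\ref{prop:red} excludes this case for large $n$. In the remaining case, \eqref{eq:rare0} gives $\mathcal M\le2\theta_1^{2K}C(\theta_1)(\mathcal N+C_n)$. So~\eqref{eq:rare} holds once $2\theta_1^{-K}C(\theta_1)\le\eta$.

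\step{Step 2: the extremal level set} Suppose that the bound on $\mathcal N$ fails for a sequence $n\to\infty$. For each such $n$ we can choose $E$ and $\varsigma$ with $\mathcal N$ as large as we wish in terms of $n$. Choose $(R,s,\lambda)$ that attains at least half of the supremum in~\eqref{eq:N}. Then $\omega(s)\le C_n\lambda^q/\mathcal N$, so $s$ is as small as we wish.

Write $\lambda=\tau^{1.002}$ and $S=\tau^{-0.01}s$. The bound on $\omega(s)$ shows that $S\le1$. If $\tau\le\tau_0$, Proposition~\ref{prop:harm}, Lemma~\ref{lem:tilt} and Markov's inequality give
\[
\mathcal N\lesssim\lambda^q\tau^{-k}\,\frac{\omega(S)}{\omega(s)}\,(\mathcal N+C_n)\lesssim\tau^{0.96}\,\mathcal N .
\]
Therefore $\lambda$ is bounded below by a positive constant that does not depend on $n$.

We dilate $A=B_R\cap\{\beta(\cdot,s)>\lambda\}$ and $\Omega=B_{R+1}$ so that $s=1$, and we set $m=|A|$. By~\eqref{eq:N} and the Lipschitz bound for $\beta$, we have $\Cp(A)\lesssim m$. By~\eqref{eq:rare} and Lemma~\ref{lem:chain}, for fixed $r>0$, $\theta>1$ and $\rho\le1$,
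\begin{equation}\label{eq:two}
|\Omega\cap\{\Theta(\cdot,r)>\theta\}|=o(m),\qquad\int_\Omega\beta^*(y,\rho)^{q+2}d\sigma(y)\lesssim\sqrt\rho\,m .
\end{equation}
The distance from $A$ to $\Omega^c$ is as large as we wish in terms of $n$. Thus points outside $\Omega$ contribute $o(m)$ to all the integrals below.

By Lemma~\ref{lem:cap}, Proposition~\ref{prop:mono} and~\eqref{eq:two}, there is $A'\subset A$ with $|A'|\ge m/2$ and the following two properties. Lemma~\ref{lem:dense} applies to $A'$ at all scales up to $5$, with right sides $O(m)$. Moreover $\Theta(x,r)\le2$ for $x\in A'$ and $1\le r\le5$. We shall find points of $A'$ where $\beta(\cdot,1)\to0$, which contradicts the lower bound on $\lambda$.

\step{Step 3: the boundary is close to a hyperplane} For $x\in A'$ let $\mu_x=\big(\int_2^5p_r(x,\cdot)\,dr\big)\sigma$, a measure of bounded mass. We claim that, for every $\eta>0$,
\begin{equation}\label{eq:pairs}
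\int_{A'}(\mu_x\otimes\mu_x)\{(y,y'):|\mathsf a(y,y')|>2\eta\}\,dx=o(m).
\end{equation}
By dominated convergence we may replace the first factor by $p_r(x,\cdot)\sigma$, with $r\in[2,5]$ fixed. Let $\rho$ be small and $h=\rho^2$. We insert an intermediate point $x'$, writing $p_r(x,y)=\int p_{r-h}(x,x')p_h(x',y)\,dx'$. Let $g=P_{r-h}\chi_{A'}$ and $U=P_hg$. The pair $(x',y)$ is then distributed according to
\[
d\mathfrak m=g(x')\,p_h(x',y)\,dx'\,d\sigma(y).
\]

Let $\mathcal Z$ be a set of pairs, and suppose that $\int\chi_{\mathcal Z}\,g\,p_h\,dx'\le\delta$ for all $y$ outside a set $\Sigma_0$. Since $\min\{U,\delta\}\le\delta^{\kappa/2}U^{1-\kappa/2}$, Lemma~\ref{lem:dense} gives
\begin{equation}\label{eq:sections}
\mathfrak m(\mathcal Z)\le C\delta^{\kappa/2}m+\sigma(\Sigma_0),
\end{equation}
with $C$ independent of $h$. In particular $\mathfrak m\{g(x')<\eta_1\}\lesssim\eta_1^{\kappa/2}m$. For a set $N\subset\He^n$, \eqref{eq:cal} gives $\int(P_h\chi_N)^2d\sigma\lesssim h^{-1/2}|N|$. So~\eqref{eq:sections} also shows that $\mathfrak m\{x'\in N\}=o(m)$ whenever $|N|=o(m)$.

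Next we bound the density at $x'$ from below. For $u\in[2\rho,3\rho]$, Lemma~\ref{lem:kernel} and~\eqref{eq:rev} give
\begin{align*}
\Theta(x',u)&\ge\sqrt{2\pi u}\,\big(X_{\nu(y)}P_u\chi_E\big)(x')-Cn^{-1/2}\\
&\ge e^{-\ell_{H_y}(x')^2/(2u)}-C\big(P_{u-\rho}|P_\rho(\chi_E-\chi_{H_y})|(x')\big)^{1/2}-Cn^{-1/2}.
\end{align*}
If $\bar\Theta(x')$ is the maximum of $\Theta(x',u)$ over these $u$, it follows that
\[
\int(1-\bar\Theta(x'))_+\,p_h(x',y)\,dx'\lesssim\rho+\beta^*(y,\rho)^{1/2}+n^{-1/2}.
\]
Let $\eta_2>0$. By~\eqref{eq:two} and~\eqref{eq:sections}, $\mathfrak m\{\bar\Theta(x')<1-\eta_2\}\le\eta_2m$ for small $\rho$ and large $n$.

Call $x'$ \emph{good} if $g(x')\ge\eta_1$ and $\int_1^{10}\mathcal D(x',u)\,du/u\le3\eta_2$. The set $\{g\ge\eta_1\}$ has capacity $O(m)$, and $\Theta(\cdot,10)\le1+\eta_2$ in $\Omega$ outside a set of measure $o(m)$. By Proposition~\ref{prop:mono}, the points that are not good have $\mathfrak m$-measure at most $(C\eta_1^{\kappa/2}+\eta_2+o(1))m$.

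Consider now the configurations where $x'$ is good and $|\mathsf a(x',y')|>\eta$. We integrate $x$ over all of $\He^n$ and use the semigroup property. By Chebyshev's inequality, their measure is at most
\[
C\eta^{-2}\eta_2\iint_{\{g(x')\ge\eta_1\}}p_h(x',y)\,dx'\,d\sigma(y)\le C\eta^{-2}\eta_2\,\eta_1^{-1}\int U\,d\sigma\lesssim\eta^{-2}\eta_2\,\eta_1^{-1}m .
\]

In the remaining configurations, $|\ip{z(y)-z(x')}{\nu(y')}|>\eta$. For a fixed unit vector $v$, \eqref{eq:cal} and the Gaussian tail bound give
\[
\int_{\{|\ip{z(y)-z(x')}v|>\eta\}}p_h(x',y)\,d\sigma(y)\le C(\eta)\,h\,\big(1+\Lambda_2(x',h)\big).
\]
As in~\eqref{eq:transfer}, $\int g\,\Lambda_2(\cdot,h)^2\lesssim\int U^{1-\kappa}\lesssim m$. So these configurations have measure at most $C(\eta)hm$. Choosing $\eta_1$, $\eta_2$ and $\rho$ small, in this order, proves~\eqref{eq:pairs}.

\step{Step 4: conclusion} By~\eqref{eq:pairs}, \eqref{eq:transfer} and Lemma~\ref{lem:dense}, we can choose $x\in A'$ such that $\mathsf a\to0$ in $\mu_x\otimes\mu_x$-measure and
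\begin{equation}\label{eq:energy}
\int_2^5\int|X_\nu\log p_r(x,\cdot)|^2\,p_r(x,\cdot)\,d\sigma\,dr\le C .
\end{equation}
We translate $x$ to $0$ and pass to subsequences. Unless the mass of $\mu_x$ tends to zero, we fix a typical $y'$ and rotate so that $\nu(y')=e$. In both cases there is $c\in[-\infty,\infty]$ such that $\mu_x\{z_1\in I\}\to0$ for every compact $I\subset\R\setminus\{c\}$.

We apply~\eqref{eq:split} with $l=1$. For a.e.\ $r\in[2,5]$, every limit of the corresponding functions $\bar\chi$ is constant, equal to $0$ or $1$, on each side of $\{z_1=c\}$. To see that the constants do not depend on $r$, take a nonzero test function $f(z_1)\ge0$ supported on one side. The derivative
\[
\frac d{dr}\int_Efp_r=\frac12\int_Ep_r\Delta f+\frac12\int(p_rX_\nu f-fX_\nu p_r)\,d\sigma
\]
is bounded in $L^2(2,5)$ by~\eqref{eq:energy}. So $\int_Efp_r$ converges uniformly in $r$ along a subsequence. The limit is continuous, and for a.e.\ $r$ it equals either $0$ or $\int f\gamma_r>0$. Hence the same alternative holds for all $r$.

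It follows that $\int_2^5P_r|\chi_E-\chi_H|(0)\,dr\to0$, where $H$ is a vertical half-space, the empty set, or $\He^n$. In each case $\beta(0,1)\to0$. This is the required contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:main}]
We may assume $\eps<1$. Let $d=4-\eps/2$ and fix $n\ge n_0$, with $n_0$ as in Theorem~\ref{th:weak}.

There is $\lambda_n>0$ such that $\beta(x,s)>\lambda_n$ for all $s$ whenever $x$ is a singular point of an entire minimizer. Otherwise, by compactness, minimizers that are singular at $0$ converge to a set $E$ with $0\in\de E$ and $P_1(\chi_E-\chi_H)=0$, where $H$ is a vertical half-space or is trivial. Since $\Delta p_1\in L^1$, the semigroup is analytic on $L^1$, so $P_1$ is injective on $L^\infty$. Thus $E$ is a vertical half-space, and this contradicts Theorem~\ref{th:flat}.

By the Lipschitz bound, $\beta(\cdot,s)>\lambda_n/2$ within distance $c\lambda_n\sqrt s$ of the singular set. Theorem~\ref{th:weak} now shows that, for entire minimizers, $\Sing E\cap\overline B_1$ is covered by $C_n\rho^{2d-Q}$ balls of radius $\rho$, for every $\rho\le1$.

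By Theorem~\ref{th:flat}, limits of singular points are singular. So, by compactness, for each $\rho$ there is $R$ such that the same number of balls of radius $2\rho$ covers $\Sing E\cap\overline B_1$ for every minimizer in $B_R$. For a minimizer in an arbitrary open set, we iterate this covering at small scales. Compact subsets of $\Sing E$ then have upper Minkowski dimension at most
\[
\frac{\log(C_n\rho^{2d-Q})}{\log(1/(2\rho))}.
\]
As $\rho\to0$, this tends to $Q-2d=Q-8+\eps$.
\end{proof}

\end{document}
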